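\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BW}{\mathbb W}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CS}{\mathcal S}
\newcommand{\Dir}{\mathsf D}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator*{\avg}{avg}

\title[Effective convergence of normalized Betti numbers]{Effective convergence of normalized Betti numbers in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

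\begin{abstract}
Let $X$ be an irreducible symmetric space of noncompact type and rank $r\geq 2$, and let $M$ be any $X$-manifold of finite volume $V$. We show that $b_k(M)/V$ is within $C(\log V)^{-1/4}$ of the $k$-th $L^2$-Betti number of $X$ for every $k$, and within $C(\log V)^{1-r}$ outside the tempered range. This makes effective the higher rank case of a theorem of Ab\'ert, Bergeron, Biringer and Gelander, with no compactness, thickness or congruence hypothesis.

We also show that the $R$-thin part occupies a proportion $O_R((\log V)^{1-r})$ of $M$, where the best previous bound was $O((\log^*V)^{-1/8})$. In degree one the method saves a power of the volume over every field: $\log|H_1(M;\BZ)|\leq CV^{1/r}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We first recall the qualitative theory and the rates that are known. The new results are stated in \S\ref{results}.

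\medskip

Fix an irreducible symmetric space $X$ of noncompact type, and call its quotients by torsion-free discrete groups of isometries \emph{$X$-manifolds}. For such a quotient $M$, put $b_k(M)=\dim H_k(M;\BR)$. Let $M_{<R}$ be the set of points where the injectivity radius is less than $R$, and let $M_{\geq R}$ be its complement. A sequence $(M_n)$ \emph{Benjamini--Schramm (BS) converges to $X$} if $\vol((M_n)_{<R})/\vol(M_n)\to0$ for every $R$.

Ab\'ert, Bergeron, Biringer and Gelander \cite{ABBG} proved that when $\dim X\geq4$, the normalized Betti numbers $b_k(M_n)/\vol(M_n)$ converge along every BS-convergent sequence of finite volume $X$-manifolds. In higher rank, BS-convergence to $X$ is automatic by \cite{7s}, and their theorem takes the following form. Here $b_k^{(2)}(X)$ is the $k$-th $L^2$-Betti number of $X$ per unit volume.

\begin{theorem}[{\cite[Corollary 1.5]{ABBG}}]\label{old}
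If $X$ has rank at least two, then $b_k(M_n)/\vol(M_n)\to b_k^{(2)}(X)$ for all $k$, along any sequence of pairwise non-isometric finite volume $X$-manifolds.
\end{theorem}

The proof applies the Stuck--Zimmer theorem \cite{SZ} to a weak limit, so it gives no rate. Rates are known under arithmetic restrictions. For congruence covers of a fixed compact arithmetic manifold, the injectivity radius is of order $\log\vol$ at most points, and outside the tempered range the Betti numbers obey a power saving bound \cite{7s}. Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR1,FHR2} bound thin parts in terms of the trace field. Neither approach handles arbitrary finite covers of a fixed manifold.

The first rate of BS-convergence valid for all higher rank lattices is due to Gekhtman, Machado, Solan and Yifrach \cite{GMSY}. For fixed $R$ and $V=\vol(M)\to\infty$, they prove
\begin{equation}\label{gmsy}
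\vol(M_{<R})/V=O\big((\log^*V)^{-1/8}\big),
\end{equation}
where $\log^*V$ is the number of logarithms needed to bring $V$ below $e$. They leave rates for Betti numbers to future work.

\subsection{Main results}\label{results}

From now on $X=G/K$ has dimension $d$ and rank $r\geq2$, and $G$ is the identity component of its isometry group. Let $\delta_X=\rank_{\mathbb C}G-\rank_{\mathbb C}K$. When $\delta_X>0$, the degrees with $|2k-d|\leq\delta_X$ form the \emph{tempered range}. When $\delta_X=0$, we take this range to be empty. Set
\[
c_k=\begin{cases}\delta_X\,\dfrac{r-1}{r+2}&\text{if $k$ is in the tempered range,}\\[2mm] r-1&\text{otherwise,}\end{cases}
\]
so that $c_k\geq1/4$ always.

\begin{theorem}\label{main}
There is $C=C(X)$ such that every $X$-manifold $M$ of finite volume $V\geq2$ satisfies
\[
\left|\frac{b_k(M)}{V}-b_k^{(2)}(X)\right|\leq\frac{C}{(\log V)^{c_k}}\qquad\text{for all }k.
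\]
\end{theorem}

This contains Theorem \ref{old}, since only finitely many $X$-manifolds have volume below a given bound \cite{Wang}. Our second result improves \eqref{gmsy}. It allows torsion, with the injectivity radius at a point defined as half the least displacement of a lift by a nontrivial element of the lattice.

\begin{theorem}\label{thin}
There is $C=C(X)$ such that for every lattice $\Gamma<G$ of covolume $V\geq2$ and every $R\geq1$, the quotient $M=\Gamma\backslash X$ satisfies
\[
\frac{\vol(M_{<R})}{V}\leq C\,\frac{R^{r}\vol B_X(R)}{(\log V)^{r-1}},
\]
where $B_X(R)$ is a ball of radius $R$ in $X$.
\end{theorem}

So if $h$ is the volume entropy of $X$ and $c<(r-1)/h$, the injectivity radius exceeds $c\log\log V$ outside a set of volume $o(V)$.

In degree one we can do much better, and with any coefficients.

\begin{theorem}\label{first}
There is $C=C(X)$ such that every lattice $\Gamma<G$ of covolume $V$ satisfies
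\[
\log_2|H_1(\Gamma;\BZ)|\leq CV^{1/r}.
\]
In particular, $\dim H_1(\Gamma;\mathbb F)\leq CV^{1/r}$ for every field $\mathbb F$.
\end{theorem}

The bound $o(V)$ was proved for $\mathbb F_2$ by Fr\k{a}czyk \cite{Fr}, for all fields by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}, and for $\log|H_1(\Gamma;\BZ)|$ by Slutsky \cite{Sl}, in each case for torsion-free lattices. Slutsky also treats field coefficients for lattices with torsion. His quantitative bound saves a power of the minimal injectivity radius, hence at most a power of $\log V$. Much stronger bounds are known for nonuniform lattices (see the discussion in \cite{Sl}), so the interest of Theorem \ref{first} lies in the cocompact case.

\begin{rem}
One would like to have $V^{-c}$ in place of $(\log V)^{1-r}$ in Theorem \ref{main}, and injectivity radius $c\log V$ at most points, as for congruence covers. We prove neither, and the second faces a real obstacle. Suppose $M\to M'$ is a regular cover of $X$-manifolds whose deck group has bounded exponent and order at least $\exp(\vol(M')^c)$. Every point of $M'$ lies on an essential loop of length $O(\log\vol M')$, and a bounded power of this loop lifts to $M$. So the injectivity radius of $M$ is $O(\log\log\vol M)$ everywhere, and improving the double logarithm would rule out such covers. They are the kind of covers one expects from an infinite congruence kernel (compare \cite{Lub}), and Serre's conjecture on this kernel is still open for some cocompact lattices \cite{Rap}.
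\end{rem}

\subsection{The proof, and shortcuts in higher rank}

Theorems \ref{main} and \ref{thin} both come from a statement about geodesic segments that are far longer than $\log\log V$. Let $o=eK$. For $H$ in the closed positive Weyl chamber and $k\in K$, put $\varrho(ke^Ho)=2\rho(H)$, where $2\rho$ is the sum of the positive roots with multiplicity. This is the distance from $o$ in a $G$-invariant Finsler metric. Let $m$ be the invariant probability measure on $Y=\Gamma\backslash G$, and write $\Gamma_y=g^{-1}\Gamma g$ for the stabilizer of $y=\Gamma g$.

\begin{theorem}[Shortcuts are rare]\label{short}
For every $D\geq0$ there is $C=C(X,D)$ as follows. If $\Gamma<G$ has covolume $V\geq2$, if $R\geq1$, and if $z\in X$ has $d(o,z)\leq R$, then
\[
m\big\{y:\ \varrho(\gamma z)\leq\varrho(z)+D\text{ for some }\gamma\in\Gamma_y\setminus\{1\}\big\}\leq\frac{CR^r}{(\log V)^{r-1}}.
\]
\end{theorem}

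Thus a random segment of length $(\log V)^c$, with $c<1-1/r$, is very likely to be Finsler minimizing in $M$. This is what keeps a second logarithm out of Theorem \ref{main}.

Here is the idea. A minimal parabolic subgroup $P$ is amenable, so there is an almost $P$-invariant map $F$ from $Y$ to probability measures on $M$, with supports of radius about $T=c\log V$. By property (T), $F$ is far from invariant under the negative root group of some simple root $\alpha$. An element of $\Gamma_y$ makes a $P$-orbit return close to itself, which gives two nearby points where $F$ almost agrees. Flowing both points along $\ker\alpha$ contracts their displacement onto that root group. If such returns were common, averaging over a region of volume $T^{r-1}$ in $\ker\alpha$ would show that $F$ is almost invariant under the root group after all. This is carried out in \S\ref{secreturn}.

The use of $\ker\alpha$ to isolate one root comes from Margulis' factor theorem \cite{Mar}. That device, and the opposition between amenability and property (T), also underlie \cite{SZ,NZ,GMSY}. Comparing ergodic averages at two asymptotic points is Hopf's argument. Our proof uses no factor theorem and no structure theory of stationary measures. For Theorem \ref{main} we combine Theorem \ref{short} with finite propagation speed \cite{CGT} and with the bound for the topology of thin parts in \cite{ABBG}. For Theorem \ref{first} we produce returns in the maximal abelian cover by exchanging two loops, as in the exchangeability proof of the Choquet--Deny theorem. Expansion of this cover is also used to study torsion in \cite{Rudd}.

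\section{Returns of parabolic orbits}\label{secreturn}

In this section we prove Proposition \ref{returns}, on which all of our results depend, and a lemma that helps to verify its hypotheses.

\subsection{Notation}

The constants $C,c>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $X$ and may change from line to line. For measures, $\|\cdot\|$ is the total variation norm.

The group $G$ is connected, simple and center-free. Put $|g|=d(o,go)$ and $G_R=\{g:|g|\leq R\}$. Fix a Riemannian metric $d_G$ on $G$ that is left $G$-invariant and right $K$-invariant, and let $U_\delta$ be the $\delta$-ball around $1$.

Let $G=KAN$ be an Iwasawa decomposition, with $\mathfrak a=\operatorname{Lie}A$. Put $K_0=Z_K(A)$ and $P=K_0AN$. Let $\nu$ be the $K$-invariant probability measure on $\CB=G/P$. We identify the opposite unipotent group $\bar N$ with the open dense subset $\bar NP/P$ of $\CB$. For $R\geq1$, elements of $G_R$ act on $\CB$, and on $G$ by conjugation, with Lipschitz constants at most $e^{CR}$.

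For a simple root $\alpha$, write $\bar N=\bar U_\alpha\rtimes\bar N_\alpha$, where $\bar N_\alpha$ has Lie algebra $\mathfrak g_{-\alpha}\oplus\mathfrak g_{-2\alpha}$. Let $\theta_\alpha:\bar N\to\bar N_\alpha$ be the projection, and put
\[
\CC_\alpha=\{\exp(E_1+E_2):\ E_j\in\mathfrak g_{-j\alpha},\ 1\leq\max(\|E_1\|,\|E_2\|^{1/2})\leq2\}.
\]
Fix a compact set $\Omega\subset\bar N$ with $\nu(\Omega)\geq9/10$ whose interior contains $1$ and every $\CC_\alpha$. Fix also a compact neighborhood $\Omega^+\subset\bar N$ of $\Omega$.

Let $\BW=\bigwedge^{\dim N}\mathfrak g$, with the norm induced by a Cartan inner product, and let $v_0$ be a unit vector spanning the top exterior power of $\operatorname{Lie}N$. It has weight $2\rho$, and the stabilizer of $\BR v_0$ is $P$. Write $\|g\|$ for the operator norm on $\BW$, and $J_g$ for the Jacobian of $g:\CB\to\CB$ with respect to $\nu$. Then
\begin{equation}\label{jac}
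\varrho(go)=\log\|g\|\asymp|g|,\qquad J_g(kP)=\|gkv_0\|^{-1}\quad(k\in K).
\end{equation}

We will use the following quantitative form of property (T); see \cite{Cow,CHH} and \cite[\S3]{KS}. There are $\kappa>0$ and $s\in\mathbb N$ such that in every unitary representation $\pi$ of $G$ without invariant vectors,
\begin{equation}\label{mix}
|\langle\pi(g)u,u'\rangle|\lesssim e^{-\kappa|g|}\,\CS(u)\,\CS(u').
\end{equation}
Here $\CS(u)=\|\pi(1+\Delta_K)^su\|$, where $\Delta_K$ is the Laplacian of $K$.

Finally, $\Gamma<G$ is a lattice of covolume $V\geq2$, with $M=\Gamma\backslash X$ and $Y=\Gamma\backslash G$. For functions on $Y$ we write $\pi(g)u(y)=u(yg)$. Note that $\Gamma_{yg}=g^{-1}\Gamma_yg$. We set
\[
T=c_0\log V,
\]
where the small constant $c_0=c_0(X)$ is chosen in Lemma \ref{test}.

\subsection{An almost invariant map}

\begin{lemma}\label{reiter}
If $T\geq1$, there is a right $K_0$-invariant map $F$ from $Y$ to probability densities on $M$, such that $F(y)$ is supported within distance $CT$ of $yK$ and
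\begin{equation}\label{almost}
\|F(yp)-F(y)\|_1\lesssim(1+|p|)/T\qquad(y\in Y,\ p\in P).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta_0$ be a smooth, compactly supported, $K$-invariant probability measure on $X$. Let $\mathfrak d\subset\mathfrak a$ be a ball on which all simple roots are at least $1$, and let $\zeta$ be the average of $e^H\zeta_0$ over $H\in T\mathfrak d$. Then $\zeta$ is $K_0$-invariant.

For bounded $a\in A$ we have $\|a\zeta-\zeta\|\lesssim1/T$. For bounded $n\in N$ we have $\|n\zeta-\zeta\|\lesssim e^{-T}$, because $ne^H=e^H(e^{-H}ne^H)$ and $e^{-H}ne^H\in U_{Ce^{-T}}$. Since $AN$ is transitive on $X$, any $p\in P$ is a product of an element of $K_0$ and at most $|p|+1$ elements of $AN\cap G_1$. Hence $\|p\zeta-\zeta\|\lesssim(1+|p|)/T$. Let $F(\Gamma g)$ be the image of $g\zeta$ in $M$.
\end{proof}

Call $\varphi:Y\to L^\infty(M)$ a \emph{test map} if $\|\varphi(y)\|_\infty\leq1$ and $\|\varphi(yg)-\varphi(y)\|_\infty\lesssim d_G(g,1)$ for all $y$ and $g$. The next lemma says that test maps see the variation of $F$ along some simple root.

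\begin{lemma}\label{test}
If $c_0$ is small and $T$ is large, there is a simple root $\alpha$ such that for every $\ell\in\CC_\alpha$, some test map satisfies
\[
\int_Y\langle\varphi(y),F(y\ell)-F(y)\rangle\,dm\geq c_1.
\]
Here $c_1>0$ depends only on $X$.
\end{lemma}

\begin{proof}
Fix a smooth, compactly supported, $K$-bi-invariant probability density $\chi$ on $G$, and put $\bar F=\pi(\chi)F$. Then $u=\sqrt{\bar F}$ is a $K$-invariant unit vector in $L^2(Y;L^2(M))$. Its projection to the $G$-invariant vectors has squared norm $\iint\langle u(y),u(y')\rangle\,dm\,dm$. The integrand vanishes unless $d(yK,y'K)\leq CT$, so this is at most $e^{CT}/V$. We choose $c_0$ so that it is at most $1/4$ for large $V$.

By \eqref{mix}, there is $g_0\in G$, depending only on $X$, with $\langle\pi(g_0)u,u\rangle\leq1/2$. Put $E(y)=\bar F(yg_0)-\bar F(y)$. Since $(\sqrt a-\sqrt b)^2\leq|a-b|$,
\[
\int_Y\|E(y)\|_1\,dm\geq\|\pi(g_0)u-u\|^2\geq1.
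\]
As $\chi$ is smooth, $\|E(yg)-E(y)\|_1\lesssim d_G(g,1)$. So if $\tau$ is a fixed smooth probability density supported close enough to $1$, then $\varphi_0=\pi(\tau)\operatorname{sign}E$ is a test map with $\int\langle\varphi_0,E\rangle\,dm\geq1/2$.

Define $\Psi(g)=\int\langle\varphi_0(y),F(yg)\rangle\,dm$. We have just shown that
\[
\int_G(\Psi(g_0g)-\Psi(g))\chi(g)\,dg\geq1/2.
\]
The restriction of $\Psi$ to $K$ descends to a function $\psi$ on $\CB=K/K_0$. It is uniformly Lipschitz, since $\Psi(k)=\int\langle\varphi_0(yk^{-1}),F(y)\rangle\,dm$. By \eqref{almost}, $\Psi(g)=\psi(gP)+O(1/T)$ for bounded $g$. So for large $T$, two values of $\psi$ differ by at least $1/4$.

Let $P_\alpha\supset P$ be the parabolic subgroup of semisimple rank one given by $\alpha$. Call two distinct points of $\CB$ \emph{$\alpha$-adjacent} if they have the same image in $G/P_\alpha$. By the Bruhat decomposition, any two points are joined by a chain of adjacencies of bounded length. Hence for some $\alpha$ there are $\alpha$-adjacent points with $\psi(\xi_1)-\psi(\xi_0)\geq2c_1$. Their distance is bounded below, since $\psi$ is Lipschitz.

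The group $G$ is transitive on ordered $\alpha$-adjacent pairs, and $(P,\ell P)$ is such a pair. Both $(\xi_0,\xi_1)$ and $(P,\ell P)$ lie in a fixed compact subset of this orbit. So there is a bounded $g$ with $gP=\xi_0$ and $g\ell P=\xi_1$. For large $T$ we get $\Psi(g\ell)-\Psi(g)\geq c_1$, and $\varphi(y)=\varphi_0(yg^{-1})$ is the required test map.
\end{proof}

From now on $\alpha$ denotes this root, which may depend on $\Gamma$, and $\theta=\theta_\alpha$.

\subsection{Returns are rare}

Let $\epsilon>0$ be a small constant, to be fixed in the next proposition. A \emph{window of depth $R$} is a set of the form
\[
\{x\in\bar N_\alpha:\ d_G(bxb^{-1},\ell)<\epsilon\},\qquad\text{where }\ell\in\CC_\alpha,\ b\in A,\ |b|\leq R.
\]
Replacing $\epsilon$ by $\epsilon/2$ gives its \emph{half-window}. Conjugation by $A$ rescales the gauge that defines $\CC_\alpha$. So for $R\geq1$,
\begin{equation}\label{cover}
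\begin{gathered}
\{x\in\theta(\Omega^{-1}\Omega):\ d_G(x,1)\geq e^{-R}\}\text{ is covered by}\\
O(R)\text{ half-windows of depth }O(R).
\end{gathered}
\end{equation}

\begin{proposition}\label{returns}
There are $\epsilon>0$ and $T_0$, depending only on $X$, such that the following holds when $T\geq T_0$. Let $0<\delta\leq1/2$, and let $\lambda$ be a measure of finite mass $q>0$ on the set of triples $(y,n_0,n_1)\in Y\times\Omega^+\times\Omega^+$. Assume:
\begin{enumerate}
\item[(a)] almost everywhere, $n_1P=\gamma n_0P$ for some $\gamma\in\Gamma_y$ with $|\gamma|\leq\epsilon T$;
\item[(b)] one window of depth $\epsilon T$ contains $\theta(n_0^{-1}n_1)$ almost everywhere;
\item[(c)] for $i=0,1$ there is $h_i:Y\to[0,1]$ such that the image of $\lambda$ under $(y,n_0,n_1)\mapsto yn_i$ is within $\epsilon q$ of $h_im$, and
\[
\|\pi(g)h_i-h_i\|_1\leq\epsilon q\qquad\text{for all }g\in U_\delta.
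\]
\end{enumerate}
Then $q\lesssim\big(\log(1/\delta)/T\big)^{r-1}$.
\end{proposition}

\begin{proof}
Until the last line, implicit constants are independent of $\epsilon$, and $T$ is large in terms of $\epsilon$. Let $\ell$ and $b$ define the window, take $\varphi$ from Lemma \ref{test}, and put
\[
u_0(y)=\langle\varphi(y),F(y)\rangle,\qquad u_1(y)=\langle\varphi(y\ell^{-1}),F(y)\rangle.
\]
Then $|u_i|\leq1$ and $\int(u_1-u_0)\,dm\geq c_1$.

Fix a ball $\mathfrak d_\alpha$ in the $(r-1)$-dimensional space $\ker\alpha$ on which the other simple roots are at least $1$. Put $I=\sqrt\epsilon\,T\mathfrak d_\alpha$. Below, $a=be^H$ with $H\in I$, and $\avg$ is the average over $H$. Note that $|a|\lesssim\sqrt\epsilon\,T$.

\begin{claim}\label{hopf}
For almost every triple, the points $y_i=yn_i$ satisfy
\[
|u_1(y_1a^{-1})-u_0(y_0a^{-1})|\lesssim\sqrt\epsilon\qquad\text{for all such }a.
\]
\end{claim}

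\begin{proof}
By (a), $\gamma n_0=n_1p$ for some $p\in P$ with $|p|\leq\epsilon T+C$. As $y\gamma=y$, this gives $y_0=y_1p$. So \eqref{almost} implies
\[
\|F(y_1a^{-1})-F(y_0a^{-1})\|_1\lesssim\sqrt\epsilon.
\]
On the other hand, $y_1=y_0n$ with $n=n_0^{-1}n_1$. Write $n=\bar u\,\theta(n)$, where $\bar u\in\bar U_\alpha$ is bounded. Since $e^H$ centralizes $\bar N_\alpha$,
\[
ana^{-1}=(a\bar ua^{-1})\,(b\,\theta(n)\,b^{-1}).
\]
The first factor is within $C\exp(C\epsilon T-\sqrt\epsilon\,T)\leq\epsilon$ of $1$. The second is within $\epsilon$ of $\ell$ by (b). Hence $y_1a^{-1}\ell^{-1}\in y_0a^{-1}U_{C\epsilon}$, and
\[
\|\varphi(y_1a^{-1}\ell^{-1})-\varphi(y_0a^{-1})\|_\infty\lesssim\epsilon.
\]
The claim follows from the two estimates.
\end{proof}

Let $\tau$ be a smooth probability density supported in $U_\delta$ whose derivatives of order at most $2s$ have $L^1$-norm $O(\delta^{-2s})$. Put $h_i^\circ=\pi(\tau)h_i-\int h_i\,dm$. By (c),
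\[
\int u_i(y_ia^{-1})\,d\lambda=q\int u_i\,dm+\langle u_i,\pi(a)h_i^\circ\rangle+O(\epsilon q).
\]
We have $\|h_i\|_2^2\leq\int h_i\,dm\leq2q$. Thus $\|h_i^\circ\|_2^2\leq2q$ and $\CS(h_i^\circ)^2\lesssim\delta^{-4s}q$. Expanding the square and using \eqref{mix},
\[
\big\|\avg\pi(a)h_i^\circ\big\|_2^2\lesssim\frac q{|I|}\int_{\ker\alpha}\min\big(1,\delta^{-4s}e^{-\kappa|H|}\big)\,dH\lesssim\frac{q\,(\log(1/\delta))^{r-1}}{|I|}.
\]
Now integrate Claim \ref{hopf} against $\lambda$ and average over $a$. This gives
\[
c_1q\lesssim\sqrt\epsilon\,q+\Big(q\,(\log(1/\delta))^{r-1}/|I|\Big)^{1/2}.
\]
Fix $\epsilon$ so small that the first term on the right can be absorbed. Then $|I|\asymp T^{r-1}$, and the proposition follows.
\end{proof}

\subsection{Generic position}

To arrange (b), we need to know that a nontrivial element of $G$ visibly changes the $\theta$-coordinate of most points. Fix a neighborhood $U_*=\{g\in G:\|g-1\|<c\}$ that contains no nontrivial subgroup and satisfies $U_*^2\subset G_1$. For $\gamma\in G$ and $t>0$, put
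\[
\Exc(\gamma,t)=\{\xi\in\Omega:\ \gamma\xi\in\Omega\text{ and }d_G(\theta(\xi),\theta(\gamma\xi))<t\}.
\]

\begin{lemma}\label{generic}
If $R\geq1$ and $\gamma\in G_R\setminus U_*$, then
\[
\int_K\nu\big(\Exc(k\gamma k^{-1},t)\big)\,dk\lesssim e^{CR}t^c.
\]
\end{lemma}

\begin{proof}
Let $\pr$ be the orthogonal projection of $\BW$ onto the sum of the weight spaces with weights in $2\rho-\BZ\alpha$. Then $\pr(nv_0)=\theta(n)v_0$ for $n\in\bar N$. For $\gamma\in\operatorname{End}(\BW)$, define a real analytic function on $K\times K$ by
\[
\Phi_\gamma(k,k')=\pr(kk'v_0)\wedge\pr(k\gamma k'v_0).
\]
It depends linearly on $\gamma$. Suppose $\gamma\in G$, $kk'P=n_0P$ and $k\gamma k'P=n_1P$, with $n_i\in\bar N$. Since $\|n_iv_0\|\geq1$,
\begin{equation}\label{wedge}
\Phi_\gamma(k,k')=x\cdot\theta(n_0)v_0\wedge\theta(n_1)v_0\qquad\text{for some }0<|x|\leq\|\gamma\|.
\end{equation}
Both vectors $\theta(n_i)v_0$ have $v_0$-component $1$, so the wedge vanishes only if $\theta(n_0)=\theta(n_1)$.

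We first show that if $\gamma\in G$ and $\Phi_\gamma\equiv0$, then $\gamma=1$. By \eqref{wedge}, such a $\gamma$ satisfies
\begin{equation}\label{same}
\theta(g\xi)=\theta(g\gamma\xi)\quad\text{whenever }g\xi,\ g\gamma\xi\in\bar N,
\end{equation}
for all $g\in K$ and $\xi\in\CB$. The group $\bar NAK_0$ preserves $\bar N\subset\CB$ and permutes the fibers of $\theta$, so \eqref{same} holds for all $g\in G$. The elements with this property form a normal subgroup. (For a product, argue first for $g$ in an open dense set and then use continuity.) This subgroup contains no nontrivial element of $\bar N_\alpha$, so it is trivial.

Now $\sup\|\Phi_\gamma\|$ is a seminorm on $\operatorname{End}(\BW)$, comparable to the distance from a linear subspace that meets $G$ only in $1$. The group $G$ is closed and semialgebraic in $\operatorname{End}(\BW)$. So the minimum of this distance over $\{\gamma\in G\setminus U_*:\|\gamma\|\leq x\}$ is a positive semialgebraic function of $x$, and is therefore at least $cx^{-C}$ \cite[\S2.6]{BCR}. Thus $\sup\|\Phi_\gamma\|\geq e^{-CR}$ for $\gamma\in G_R\setminus U_*$.

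If $kk'P\in\Exc(k\gamma k^{-1},t)$, then $\|\Phi_\gamma(k,k')\|\leq e^{CR}t$ by \eqref{wedge}. Finally, in a fixed finite-dimensional space of real analytic functions on a compact connected manifold, the set $\{\|\Phi\|<x\sup\|\Phi\|\}$ has measure $O(x^c)$, uniformly in $\Phi$; see \cite[Proposition 2.1]{Kl}. The lemma follows.
\end{proof}

\section{Shortcuts, and Theorems \ref{thin} and \ref{short}}

We apply Proposition \ref{returns} twice. The first application treats the elements of $\Gamma_y$ one at a time and loses a factor $e^{CR}$. We then use it to control error terms in the second, which loses only a power of $R$.

\subsection{A first bound for the thin part}

\begin{lemma}\label{crude}
For $R\geq1$, we have $m\{y:\Gamma_y\cap G_R\neq\{1\}\}\lesssim e^{CR}T^{1-r}$.
\end{lemma}

\begin{proof}
We may assume that $T$ is large and $e^R\leq T^{r-1}$, since otherwise the bound is trivial. If $\Gamma_y\cap G_R\neq\{1\}$, then $\Gamma_y$ meets $G_R\setminus U_*$: the first power of an element of $U_*\setminus\{1\}$ to leave $U_*$ lies in $U_*^2\subset G_1$.

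Put $\delta_j=e^{-C_jR}$ for $j=1,2,3$, where $C_1$ is large, $C_2$ is large in terms of $C_1$, and $C_3$ is large in terms of $C_2$. The set $G_R\setminus U_*$ is covered by $e^{O(R)}$ balls $\gamma_0U_{\delta_2}$ centered in it. So it suffices to prove that
\[
S=\{y:\Gamma_y\cap\gamma_0U_{\delta_2}\neq\emptyset\}\quad\text{satisfies}\quad m(S)\lesssim(R/T)^{r-1}.
\]

For random $k\in K$ and $\xi\in\CB$, both $\xi$ and $k\gamma_0k^{-1}\xi$ have law $\nu$, so both lie in $\Omega$ with probability at least $4/5$. Conjugating $\gamma_0$ by an element of $K$ does not change $m(S)$. So by Lemma \ref{generic}, we may assume that there is $\xi_0\in\Omega$ with $\xi_1=\gamma_0\xi_0\in\Omega$ and $d_G(\theta(\xi_0),\theta(\xi_1))\geq e^{-CR}$. By \eqref{cover}, $\theta(\xi_0^{-1}\xi_1)$ lies in a half-window of depth $O(R)$.

Let $\sigma_0$ be the normalized restriction of $\nu$ to the $\delta_1$-ball around $\xi_0$, and put $\sigma_1=\gamma_0\sigma_0$. Let $h=\pi(\tau)1_S$, where $\tau$ is a standard smooth probability density supported in $U_{\delta_2}$. Whenever $h(y)>0$, we can choose $\gamma(y)\in\Gamma_y$ within $e^{CR}\delta_2$ of $\gamma_0$. Then $\|\gamma(y)\sigma_0-\sigma_1\|\leq\epsilon$.

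Let $\lambda$ be the image of $hm\otimes\sigma_0$ under $(y,\xi)\mapsto(y,\xi,\gamma(y)\xi)$. It has mass $m(S)$. By the choice of $C_1$ and $C_2$, it is supported in $Y\times\Omega^+\times\Omega^+$ and satisfies (a) and (b). For (c), take $h_i=\int\pi(n^{-1})h\,d\sigma_i(n)$. If $g\in U_{\delta_3}$, then
\[
\|\pi(g)h_i-h_i\|_1\lesssim(\delta_3/\delta_2)\,m(S).
\]
So Proposition \ref{returns} applies with $\delta=\delta_3$ and gives the required bound.
\end{proof}

\subsection{Returns with large Jacobian}

\begin{proposition}\label{jacprop}
For $R\geq1$,
\[
\int_Y\int_{\CB}\min\Big(1,\sum_{\gamma\in\Gamma_y\cap G_R,\ \gamma\neq1}J_\gamma(\xi)\Big)\,d\nu(\xi)\,dm(y)\lesssim R^rT^{1-r}.
\]
\end{proposition}

The difficulty is that many points $\xi$ may have the same image $\gamma\xi$, which would violate the bound $h_1\leq1$ in (c). In that case we pair these points with each other.

\begin{proof}
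Let $f(\gamma)=\min(1,\max(0,R+1-|\gamma|))$, and put
\[
Z(y,\xi)=\sum_{\gamma\in\Gamma_y}f(\gamma)J_\gamma(\xi)\geq1,\qquad Q=\iint\Big(1-\frac1Z\Big)\,d\nu\,dm.
\]
The integral in the proposition is at most $2Q$. Suppose that $Q\geq\Lambda R^rT^{1-r}$ for a large constant $\Lambda$. We will show that $Q\lesssim R^rT^{1-r}$ with a constant independent of $\Lambda$, which is a contradiction. As $Q\leq1$, we know that $T$ is large and $R\leq T^{1-1/r}$.

For $y\in Y$, $\eta\in\CB$ and $\gamma\in\Gamma_y$, define weights in $[0,1]$ by
\[
t_1(y,\eta)=1,\qquad t_\gamma(y,\eta)=\frac{f(\gamma)}{Z(y,\gamma\eta)}\quad(\gamma\neq1),
\]
and put $\Sigma=\sum_\gamma t_\gamma\geq1$. Consider tuples $(y,\eta,\gamma_0,\gamma_1)$, where $\gamma_0\neq\gamma_1$ lie in $\Gamma_y$. Let $\mathbf P$ be the measure on such tuples with density $t_{\gamma_0}t_{\gamma_1}/\Sigma$ with respect to $m$, $\nu$ and counting measure. Put $\xi_i=\gamma_i\eta$. Then $\xi_1=\gamma\xi_0$, where $\gamma=\gamma_1\gamma_0^{-1}$ is a nontrivial element of $\Gamma_y\cap G_{2R+2}$.

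\begin{claim}\label{coupling}
The mass of $\mathbf P$ is at least $Q$, and the image of $\mathbf P$ under $(y,\xi_i)$ is at most $2\,m\otimes\nu$.
\end{claim}

\begin{proof}
Substituting $\xi=\gamma\eta$ and using $f(\gamma)=f(\gamma^{-1})$, we find that for bounded $u$,
\[
\sum_{\gamma\neq1}\int t_\gamma(y,\eta)u(\gamma\eta)\,d\nu(\eta)=\int u(\xi)\Big(1-\frac1{Z(y,\xi)}\Big)\,d\nu(\xi).
\]
Since $\sum_{\gamma_1}t_{\gamma_1}/\Sigma=1$, this gives the second assertion. It also gives $\iint(\Sigma-1)=Q$. The mass of $\mathbf P$ is $\iint(\Sigma^2-\sum t_\gamma^2)/\Sigma$, and the first assertion follows because $\sum t_\gamma^2\leq\Sigma$.
\end{proof}

We next pass to a single window. Let $Y'=\{y:\Gamma_y\cap G_1=\{1\}\}$. Then $m(Y\setminus Y')\lesssim T^{1-r}$ by Lemma \ref{crude}. For $y\in Y'$, the set $\Gamma_y\cap G_{2R+2}$ has at most $e^{CR}$ elements, and only the identity lies in $U_*$.

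The measure $\mathbf P$ is invariant under the natural action of $K$, so each $\xi_i$ is distributed according to a multiple of $\nu$. Hence $\xi_0,\xi_1\in\Omega$ on at least $4/5$ of the mass. By Claim \ref{coupling}, the tuples with $y\notin Y'$ have mass $O(T^{1-r})$. Those with $y\in Y'$ and $\xi_0\in\Exc(\gamma,t)$ have mass at most
\[
2\int_{Y'}\ \sum_{\gamma\in\Gamma_y\cap G_{2R+2},\ \gamma\neq1}\nu(\Exc(\gamma,t))\,dm(y)\lesssim e^{CR}t^c\,T^{1-r}.
\]
Here we averaged over the action of $K$ on $Y'$ and applied Lemma \ref{generic}, and used Lemma \ref{crude} to bound the measure of the set where the sum is nonempty. Take $t=e^{-C'R}$ with $C'$ large, so that this mass is also $O(T^{1-r})$.

For large $\Lambda$, it follows that $\xi_0,\xi_1\in\Omega$ and $d_G(\theta(\xi_0),\theta(\xi_1))\geq t$ on a set of mass at least $Q/2$. By \eqref{cover}, one half-window of depth $O(R)$ contains $\theta(\xi_0^{-1}\xi_1)$ on a subset of mass $\gtrsim Q/R$.

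Choose an $e^{CR}$-Lipschitz function $\psi:\CB\times\CB\to[0,1]$ as follows. It equals $1$ when $\xi_0,\xi_1\in\Omega$ and $\theta(\xi_0^{-1}\xi_1)$ is in this half-window. It vanishes unless $\xi_0,\xi_1\in\Omega^+$ and $\theta(\xi_0^{-1}\xi_1)$ is in the window. Let $\lambda$ be the image of $\frac12\psi(\xi_0,\xi_1)\mathbf P$ under $(y,\xi_0,\xi_1)$. Its mass satisfies
\begin{equation}\label{qlower}
q\gtrsim Q/R\geq\Lambda T^{1-r}.
\end{equation}
Conditions (a) and (b) of Proposition \ref{returns} hold because $R\leq T^{1-1/r}$.

\begin{claim}
Condition (c) holds with $\delta=e^{-C''R}$, for a constant $C''$.
\end{claim}

\begin{proof}
We treat $i=0$, the other case being symmetric. The density of $(y,\xi_0)$ under $\lambda$ is
\[
H(y,\xi)=\frac12\sum_{\gamma_0\neq\gamma_1}J_{\gamma_0^{-1}}(\xi)\,\frac{t_{\gamma_0}t_{\gamma_1}}{\Sigma}(y,\gamma_0^{-1}\xi)\ \psi(\xi,\gamma_1\gamma_0^{-1}\xi),
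\]
and $H\leq1$ by Claim \ref{coupling}. So $yn_0$ has density
\[
h_0(y)=\int_{\Omega^+}H(yn^{-1},n)\,d\nu(n)\leq1.
\]

Let $b\in U_{C\delta}$. Replacing $y$ by $yb$ conjugates $\Gamma_y$ by $b$. Only elements of $\Gamma_y\cap G_{R+2}$ enter into $H(y,\xi)$ and $H(yb,\xi)$, and both vanish if this set is trivial. If $y\in Y'$, there are at most $e^{CR}$ such elements, and conjugation moves each by at most $e^{CR}\delta$. Every function of these elements in the formula is bounded by $e^{CR}$ and is $e^{CR}$-Lipschitz, and the denominators $Z$ and $\Sigma$ are at least $1$. Therefore $|H(yb,\xi)-H(y,\xi)|\leq e^{CR}\delta$ on $Y'$.

Apply this with $b=ngn^{-1}$, where $g\in U_\delta$ and $n\in\Omega^+$. By Lemma \ref{crude},
\[
\|\pi(g)h_0-h_0\|_1\leq e^{CR}\delta\cdot m\{y:\Gamma_y\cap G_{R+2}\neq\{1\}\}+m(Y\setminus Y')\lesssim T^{1-r}
\]
once $C''$ is large. By \eqref{qlower}, this is at most $\epsilon q$ for large $\Lambda$.
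\end{proof}

Proposition \ref{returns} now gives $q\lesssim(R/T)^{r-1}$. So $Q\lesssim R^rT^{1-r}$ by \eqref{qlower}, as required.
\end{proof}

\subsection{The proof of Theorem \ref{short}}

Write $z=ke^Ho$ with $H$ in the closed positive chamber, and suppose $\varrho(\gamma z)\leq\varrho(z)+D$. Then $|\gamma|\leq d(o,\gamma z)+d(o,z)\lesssim R+D$. By \eqref{jac},
\[
e^{\varrho(\gamma z)}\geq\|\gamma ke^Hv_0\|=e^{\varrho(z)}J_\gamma(kP)^{-1},
\]
so $J_\gamma(kP)\geq e^{-D}$. Since $m$ is $K$-invariant, the integral over $Y$ in Proposition \ref{jacprop} is the same for every $\xi$. The theorem follows from that proposition, with $\xi=kP$ and radius $C(R+D)$. \qed

\subsection{The proof of Theorem \ref{thin}}

Suppose $yK\in M_{<R}$, and choose a nontrivial $\gamma\in\Gamma_y$ with $|\gamma|<2R$. If $z$ is the midpoint of $[o,\gamma^{-1}o]$, then $z$ and $\gamma z$ both lie in $B(o,R)$. Let $z_0$ be one of these two points with the larger value of $\varrho$. As $\varrho$ is Lipschitz, every $z'\in B(z_0,1)$ satisfies $\varrho(\gamma^{\pm1}z')\leq\varrho(z')+D$, for a suitable sign and some $D=D(X)$. Integrating Theorem \ref{short} over $z'\in B(o,R+1)$ gives
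\[
\vol B_X(1)\cdot\frac{\vol(M_{<R})}V\lesssim\frac{R^r\vol B_X(R+1)}{(\log V)^{r-1}}.
\]
Since $\vol B_X(R+1)\lesssim\vol B_X(R)$, we are done. \qed

\section{Harmonic forms and Theorem \ref{main}}

In the first two subsections, $\Gamma<G$ is torsion-free and the degree $k$ is fixed. Let $(\omega_i)$ be an orthonormal basis of the space of $L^2$ harmonic $k$-forms on $M$, and put $\Theta(x)=\sum_i|\omega_i(x)|^2$.

\subsection{Reduction to the thick part}

We have no control of $\Theta$ in the thin part. The next lemma avoids it at the cost of a constant factor, which is harmless whenever $b_k^{(2)}(X)=0$.

\begin{lemma}\label{reduce}
For any fixed $R_0\geq1$,
\[
b_k(M)\lesssim_{R_0}\vol(M_{<R_0})+\int_{M_{\geq R_0}}\Theta.
\]
\end{lemma}

\begin{proof}
We use the stable thick-thin decomposition of \cite[Lemma 4.1 and Proposition 4.2]{ABBG}. There is $\epsilon_0=\epsilon_0(X)\in(0,1/10)$ such that $M$ is the union of two submanifolds $M_\pm$ with a common compact boundary, where $M_+\subset M_{\geq\epsilon_0}$ and all Betti numbers of $M_-$ and $\partial M_-$ are $O(\vol(M_{<1}))$. Hence the kernel of $H^k(M)\to H^k(M_+)$, which is a quotient of $H^k(M_-,\partial M_-)$, has dimension $O(\vol(M_{<1}))$.

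Put $\epsilon_1=\epsilon_0/100$, and choose a maximal $\epsilon_1$-separated subset of $M_{\geq\epsilon_0/2}$. The balls of radius $2\epsilon_1$ around its points are convex, and their union $O$ contains $M_+$. Their nerve $\mathcal N$ is a finite complex of bounded degree that is homotopy equivalent to $O$. Call a simplex \emph{interior} if its vertices lie in $M_{\geq\epsilon_0}$. By volume comparison, only $O(\vol(M_{<1}))$ simplices are not interior.

Identify chains and cochains of $\mathcal N$ using the standard inner product. The $k$-cochains that are both cycles and cocycles form a space of dimension $b_k(O)$. Let $\mathcal H$ consist of those supported on interior simplices. By the above,
\begin{equation}\label{bH}
b_k(M)\leq\dim\mathcal H+C\vol(M_{<1}).
\end{equation}

Choose a smooth partition of unity for the balls, with uniformly bounded derivatives on $M_{\geq\epsilon_0/2}$. It defines a homotopy equivalence $O\to\mathcal N$. For $u\in\mathcal H$, let $\Wh(u)$ be the pullback of the Whitney form of $u$. This form is closed and has compact support in $O$, so it extends by zero to $M$, and $\|\Wh(u)\|_2\lesssim\|u\|$.

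A homotopy inverse $\iota:\mathcal N\to O$ is obtained by sending the barycenter of each simplex into the corresponding intersection of balls, and coning geodesically. Each $\iota(\sigma)$ has bounded volume and lies within $4\epsilon_1$ of the vertices of $\sigma$. As $u$ is both a cycle and a cocycle, $\int_{\iota(u)}\Wh(u)=\|u\|^2$.

Let $\Pi$ be the orthogonal projection onto $L^2$ harmonic forms. The form $\Wh(u)-\Pi\Wh(u)$ is smooth and lies in the $L^2$-closure of $dC_c^\infty$, so it is exact \cite[Theorem 24]{dR}. For interior $k$-simplices $\sigma$, put $\mathcal Au(\sigma)=\int_{\iota(\sigma)}\Pi\Wh(u)$. Then $\langle\mathcal Au,u\rangle=\|u\|^2$, so $\|\mathcal Au\|\geq\|u\|$ on $\mathcal H$. Therefore
\[
\dim\mathcal H\leq\|\mathcal A\|_{\mathrm{HS}}^2\lesssim\sum_{\sigma\text{ interior}}\ \sum_i\Big|\int_{\iota(\sigma)}\omega_i\Big|^2\lesssim\int_{M_{\geq\epsilon_0/2}}\Theta.
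\]
The last step is the interior elliptic estimate on balls of radius $10\epsilon_1$ around interior vertices. The same estimate shows that $\Theta\lesssim1$ on $M_{\geq\epsilon_0/2}$. Together with \eqref{bH}, this proves the lemma.
\end{proof}

\subsection{Harmonic forms and Dirichlet domains}

Let $\mu$ be the measure on $[0,\infty)$ with $\int e^{-tx^2}d\mu(x)=\operatorname{tr}e^{-t\Delta_k}(o,o)$, where $\Delta_k$ is the Laplacian on $k$-forms of $X$. We need the following facts from Olbrich \cite[Theorem 1.1, Proposition 1.2 and \S4]{Ol}.
\begin{itemize}
\item We have $b_k^{(2)}(X)=0$ unless $\delta_X=0$ and $k=d/2$.
\item If $|2k-d|>\delta_X$, then $\mu$ vanishes near $0$.
\item In the tempered range, $\operatorname{tr}e^{-t\Delta_k}(o,o)\lesssim t^{-\delta_X/2}$ for $t\geq1$.
\end{itemize}
Assume that $b_k^{(2)}(X)=0$. Put $p=\delta_X$ in the tempered range and $p=r+3$ otherwise. Then $\mu([0,x])\lesssim x^p$ for $x\leq1$, while $\mu([0,x])\lesssim x^d$ for $x\geq1$. So for each Schwartz function $f$,
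\begin{equation}\label{spec}
\int|f(2^jx)|^2\,d\mu(x)\lesssim_f2^{-jp}\qquad(j\geq0).
\end{equation}

\begin{proposition}\label{bergman}
If $b_k^{(2)}(X)=0$ and $R_0=R_0(X)$ is large, then
\[
\frac1V\int_{M_{\geq R_0}}\Theta\lesssim T^{-c_k}.
\]
\end{proposition}

\begin{proof}
Let $\Dir=d+d^*$ on $X$. Fix a real, even Schwartz function $f$ with $f(0)=1$ whose Fourier transform is supported in $[-1,1]$. Put $f_1(x)=(f(x)-f(2x))/x$, a Schwartz function whose Fourier transform is supported in $[-2,2]$. For a unit vector $v\in\bigwedge^kT_o^*X$, let $\mathbf v$ be the point mass $v$ at $o$, and define
\[
\phi_j=f(2^j\Dir)\mathbf v,\qquad w_j=2^jf_1(2^j\Dir)\mathbf v.
\]
These are smooth forms, with $\phi_j-\phi_{j+1}=\Dir w_j$. By finite propagation speed \cite{CGT}, they are supported within distance $2^j$ and $2^{j+1}$ of $o$ respectively. Moreover $\langle\omega,\phi_0\rangle=\langle\omega(o),v\rangle$ for every smooth form with $\Dir\omega=0$. By \eqref{spec},
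\[
\|\phi_j\|_2^2\lesssim2^{-jp},\qquad\|w_j\|_2^2\lesssim2^{j(2-p)}.
\]

For $y\in Y$, identify $M$ with $\Gamma_y\backslash X$, so that $o$ lies over $yK$. The open set
\[
\mathcal O_y=\{z\in X:\ \varrho(z)<\varrho(\gamma z)\text{ for all }\gamma\in\Gamma_y\setminus\{1\}\}
\]
injects into $M$. Put $\chi_y(z)=\min(1,d(z,X\setminus\mathcal O_y))$, and let $E_y$ be the closed $1$-neighborhood of $X\setminus\mathcal O_y$. Then $\chi_y$ is $1$-Lipschitz, and $d\chi_y=0$ almost everywhere outside $\mathcal O_y\cap E_y$. If $z\in E_y$, then $\varrho(\gamma z)\leq\varrho(z)+C$ for some $\gamma\neq1$ in $\Gamma_y$. So Theorem \ref{short} and Fubini give
\begin{equation}\label{bad}
\int_Y\|w_j\|_{L^2(E_y)}^2\,dm(y)\lesssim2^{j(r+2-p)}\,T^{1-r}.
\end{equation}

Suppose $yK\in M_{\geq R_0}$. For large $R_0$, we have $\chi_y=1$ on the support of $\phi_0$. Let $\omega$ be the lift of a harmonic form of $L^2$-norm one on $M$. Since $M$ is complete, $\Dir\omega=0$, and so $\langle\omega,\Dir(\chi_yw_j)\rangle=0$. For any $n\geq0$ we get
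\[
\langle\omega(o),v\rangle=\langle\omega,\chi_y\phi_0\rangle=\langle\omega,\chi_y\phi_n\rangle-\sum_{j<n}\langle\omega,[\Dir,\chi_y]w_j\rangle.
\]
All forms paired with $\omega$ on the right vanish almost everywhere outside $\mathcal O_y$, and $\|\omega\|_{L^2(\mathcal O_y)}\leq1$. Also, $|[\Dir,\chi_y]w_j|\leq|d\chi_y|\,|w_j|$. Therefore
\[
\sup_\omega|\langle\omega(o),v\rangle|\leq\|\phi_n\|_2+\sum_{j<n}\|w_j\|_{L^2(E_y)}.
\]
Now $\Theta(yK)$ is the sum of the squares of these suprema, as $v$ runs over an orthonormal basis. By Minkowski's inequality and \eqref{bad},
\[
\Big(\frac1V\int_{M_{\geq R_0}}\Theta\Big)^{1/2}\lesssim2^{-np/2}+T^{(1-r)/2}\sum_{j<n}2^{j(r+2-p)/2}.
\]
If $p=r+3$, let $n\to\infty$. Otherwise $p=\delta_X\leq r$, and we choose $n$ with $2^{n(r+2)}\asymp T^{r-1}$. In both cases the right side is $O(T^{-c_k/2})$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

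Let $M=\Gamma\backslash X$ be a finite volume $X$-manifold. The cover $M'=(\Gamma\cap G)\backslash X$ has bounded degree, and $b_k(M)\leq b_k(M')$ by transfer. If $b_k^{(2)}(X)=0$, apply Lemma \ref{reduce}, Proposition \ref{bergman} and Theorem \ref{thin} to $M'$. Since $c_k\leq r-1$, they give $b_k(M)\lesssim V(\log V)^{-c_k}$.

The remaining case is $\delta_X=0$ and $k=d/2$. The Gauss--Bonnet formula for finite volume quotients \cite{Ha,CG} gives
\[
\sum_j(-1)^jb_j(M)=(-1)^{d/2}\,b_{d/2}^{(2)}(X)\,V.
\]
We have just shown that each term with $j\neq d/2$ is $O(V(\log V)^{1-r})$, so the theorem follows. \qed

\section{Abelian covers and Theorem \ref{first}}

In this section we call the given lattice $\Gamma'$, with covolume $V'$, quotient $Y'=\Gamma'\backslash G$ and probability measure $m'$. The notation of \S\ref{secreturn} refers to $\Gamma=[\Gamma',\Gamma']$. By property (T) this is again a lattice, and
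\[
V=|H_1(\Gamma';\BZ)|\cdot V'.
\]
By Wang's finiteness theorem \cite{Wang}, we may assume that $V'$ is large. Our goal is to show that $T\lesssim(V')^{1/r}$.

Let $\sigma_0$ and $\sigma_1$ be smooth probability measures on $\Omega$, supported near $1$ and near a point of $\CC_\alpha$ respectively. Take the supports so small that one window of depth $0$ contains $\theta(n_0^{-1}n_1)$ for all $n_i\in\operatorname{supp}\sigma_i$. There are finitely many possibilities for $\alpha$, so these choices can be made in advance.

\subsection{Paths between two random points}

A piece of a flat with volume much larger than $V'$ passes near most points of $Y'$. We use this in the following form.

\begin{lemma}\label{paths}
For each $\epsilon'>0$ there is $L_0$ as follows. Suppose $V'\geq L_0$, and put $L=L_0(V')^{1/r}$. Then there are probability measures $\mu_i^{x,w}$ on $G$, for $i=0,1$ and $x,w\in Y'$, such that
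\[
\iint\|\mu_i^{x,w}*\sigma_j-\sigma_i\|\,dm'(x)\,dm'(w)\leq\epsilon'\qquad(i,j\in\{0,1\}).
\]
Moreover, outside a set of pairs $(x,w)$ of measure at most $\epsilon'$, both $\mu_i^{x,w}$ are supported on $\{g\in G_{CL}:xg=w\}$.
\end{lemma}

\begin{proof}
Choose the following independently: a point $x$ with law $m'$; points $n$ and $\eta$ with laws $\sigma_i$ and $\sigma_j$; an element $a=e^H$ with $H$ uniform in $L\mathfrak d$, where $\mathfrak d$ is as in Lemma \ref{reiter}; and $p\in P$ with a fixed smooth law supported so near $1$ that $p\Omega\subset\Omega^+$. Put $g=nap$, so that $|g|\lesssim L$.

\begin{claim}\label{equi}
If $L_0$ is large, the law of $(x,xg,g\eta)$ is within $\epsilon'/4$ of $m'\otimes m'\otimes\sigma_i$.
\end{claim}

\begin{proof}
Write $p\eta=n'P$ with $n'\in\Omega^+$, and put $n_1=n\cdot an'a^{-1}$ and $b=(n')^{-1}p$. Then
\[
g\eta=n_1P,\qquad g=n_1ab.
\]
The element $b$ is a function of $(p,\eta)$. It has a fixed smooth, compactly supported density on $G$, because $(p,\eta)\mapsto(n',p)$ and $(n',p)\mapsto(n')^{-1}p$ are open embeddings. As $an'a^{-1}\in U_{Ce^{-L}}$, the conditional law of $n_1$ given $(x,a,p,\eta)$ is within $Ce^{-L}$ of $\sigma_i$. Up to this error, we may replace $(x,xg,g\eta)$ by $(x,xnab,nP)$.

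The point $x_1=xn$ has law $m'$ and is independent of $(n,a,b)$. So it suffices to show that the law of $(x_1,x_1ab)$ is close to $m'\otimes m'$. Put $w=x_1ab$. This point has law $m'$ and is independent of $(a,b)$, and $x_1=wb^{-1}a^{-1}$.

By Lemma \ref{crude} for $\Gamma'$, outside a set of $w$ of measure $O((\log V')^{1-r})$, the map $g\mapsto wg$ is injective on a fixed neighborhood of the support of $b^{-1}$. For such $w$, the density $\chi_w$ of $wb^{-1}$ with respect to $m'$ satisfies $\CS(\chi_w)^2\lesssim V'$. The conditional density of $x_1$ given $w$ is $\avg\pi(a)\chi_w$, and \eqref{mix} gives
\[
\big\|\avg\pi(a)\chi_w-1\big\|_2^2\lesssim\frac{V'}{L^r}\int_{\mathfrak a}e^{-\kappa|H|}\,dH\lesssim L_0^{-r}.
\]
This proves the claim.
\end{proof}

Let $\mathbf Q$ be the law of $(x,xg)$, and let $\mu_i^{x,w}$ be the conditional law of $g$ given $(x,xg)=(x,w)$. Neither depends on $j$. Since $\eta$ is independent of $(x,g)$, the conditional law of $g\eta$ is $\mu_i^{x,w}*\sigma_j$. By Claim \ref{equi},
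\[
\|\mathbf Q-m'\otimes m'\|\leq\epsilon'/4,\qquad\int\|\mu_i^{x,w}*\sigma_j-\sigma_i\|\,d\mathbf Q\leq\epsilon'/2.
\]
The support condition holds $\mathbf Q$-almost everywhere, so the lemma follows.
\end{proof}

\subsection{The proof of Theorem \ref{first}}

Apply Lemma \ref{paths} with $\epsilon'$ much smaller than $\epsilon$. Choose $y\in Y$ and $w\in Y'$ independently, with laws $m$ and $m'$, and let $x\in Y'$ be the image of $y$. Given these points, choose $g_0,g_1,g_2$ and $\eta$ independently, with laws $\mu_0^{x,w}$, $\mu_1^{x,w}$, $\mu_0^{w,x}$ and $\sigma_0$. Put
\[
\xi_0=g_0g_2g_1\eta,\qquad\xi_1=g_1g_2g_0\eta.
\]
By three applications of the lemma, the law of $(y,\xi_i)$ is within $3\epsilon'$ of $m\otimes\sigma_i$.

So with probability $1-O(\epsilon')$, we have $\xi_i\in\operatorname{supp}\sigma_i$ for $i=0,1$, and the elements $g_0,g_1,g_2$ lie in $G_{CL}$ and satisfy $xg_0=xg_1=w$ and $wg_2=x$. On this event, $g_0g_2$ and $g_1g_2$ lie in $\Gamma'_x$. Their commutator
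\[
\gamma=(g_1g_2)(g_0g_2)(g_1g_2)^{-1}(g_0g_2)^{-1}=(g_1g_2g_0)(g_0g_2g_1)^{-1}
\]
therefore lies in $[\Gamma'_x,\Gamma'_x]=\Gamma_y$. It satisfies $|\gamma|\lesssim L$ and $\gamma\xi_0=\xi_1$.

Let $\lambda$ be the law of $(y,\xi_0,\xi_1)$ restricted to this event. Its mass $q$ is at least $1/2$. It satisfies (b), and it satisfies (c) with $h_0=h_1=1$ and $\delta=1/2$. If $T/L$ exceeded a large constant, then (a) would hold as well, and Proposition \ref{returns} would give $1/2\leq q\lesssim T^{1-r}$, which is false for large $T$. Hence $T\lesssim L$, and
\[
\log|H_1(\Gamma';\BZ)|\leq\log V\lesssim(V')^{1/r}.
\]
The statement about fields follows, since $H_1(\Gamma';\mathbb F)=H_1(\Gamma';\BZ)\otimes\mathbb F$. \qed

\end{document}
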